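\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\calC}{\mathcal C}
\newcommand{\calF}{\mathcal F}
\newcommand{\calL}{\mathcal L}
\newcommand{\bs}{\mathbf s}
\newcommand{\bd}{\mathbf d}
\newcommand{\bw}{\mathbf w}
\newcommand{\bD}{\mathbf D}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\Nm}{Nm}

\title[Quantum positivity]{Quantum positivity for skew-symmetrizable and generalized cluster algebras}
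\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that quantum cluster monomials have positive Laurent expansions for skew-symmetrizable exchange matrices of any rank and shape, provided that at most one prime is \emph{bad} for the symmetrizer. This holds, for example, whenever the symmetrizer consists of powers of one prime. For arbitrary symmetrizers we obtain positivity for all matrices built by mutations and triangular extensions. Both results extend to generalized quantum cluster algebras whose exchange polynomials are products of binomials. The proof realizes Laurent coefficients as graded dimensions of finite-dimensional modules, over a field of suitably chosen characteristic, and lifts mutation to these modules by means of a fermionic Fock space.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

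Fomin and Zelevinsky \cite{FZ} conjectured that the Laurent expansion of a cluster variable in any cluster has nonnegative coefficients. Lee and Schiffler \cite{LS} settled the skew-symmetric case, and Gross, Hacking, Keel and Kontsevich \cite{GHKK} the skew-symmetrizable case. Burcroff, Lee and Mou \cite{BLM} extended the theorem to the generalized cluster algebras of Chekhov and Shapiro \cite{CS}. After quantization \cite{BZ,BCDX}, each Laurent coefficient becomes a Laurent polynomial in a parameter $v$, and the results above only control its value at $v=1$. This paper concerns the stronger statement that it lies in $\N[v^{\pm1}]$, where $\N=\Z_{\ge0}$.

Davison \cite{Dav} proved this for skew-symmetric exchange matrices, and Davison and Mandel \cite{DM} gave a second proof with scattering diagrams. Both use Donaldson--Thomas theory. Much less is known for skew-symmetrizable matrices. Rank two, polynomial exchange relations included, is due to Rupel \cite{Rup}. Tang \cite{Tang} recently treated rank three. That proof relies on a theorem for mutation-acyclic matrices of any rank, announced there as the result of a companion manuscript.

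The strategy of \cite{GHKK,DM,BLM} is to prove that all theta functions are positive. In the quantum skew-symmetrizable setting this is false already in rank two \cite{LLRZ,CFM}. We therefore replace theta functions by characters of modules. The main results are stated in Sections~\ref{ss:ord} and~\ref{ss:gen}.

\subsection{Positivity of quantum cluster algebras}\label{ss:ord}

Let $B=(b_{ij})$ be the square exchange matrix of a quantum seed, and let $(d_i)$ be the symmetrizer given by the compatibility condition, so that $d_ib_{ij}=-d_jb_{ji}$. Put $\bd=\lcm(d_i)$.

\begin{defn}
A prime $\ell$ is \emph{bad} if there are three distinct indices $i,k,j$ such that the largest power of $\ell$ dividing $\bd$ divides neither $d_ib_{ik}$ nor $d_kb_{kj}$.
\end{defn}

A \emph{triangular extension} joins two exchange matrices by arrows that all point from the first to the second. Let $\mathfrak P$ be the class generated from the $1\times1$ zero matrix by mutations and triangular extensions.

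\begin{thm}\label{thm:main}
Suppose that
\begin{enumerate}
\item[(a)] at most one prime is bad, or
\item[(b)] $B$ belongs to $\mathfrak P$.
\end{enumerate}
Then the Laurent expansion of every quantum cluster monomial in every quantum cluster has coefficients in $\N[v^{\pm1}]$.
\end{thm}

Condition (a) holds in each of the following situations.
\begin{itemize}
\item All $d_i$ are powers of one prime, and $B$ is otherwise arbitrary. This covers every matrix with symmetrizer in $\{1,2,4\}$ or $\{1,3\}$, the values occurring in finite and affine Lie theory.
\item $\bd$ divides every $d_ib_{ij}$.
\item The rank is at most three. Indeed, $d_i$ and $d_k$ both divide $d_ib_{ik}$. So a bad prime needs three indices at which its valuation is not maximal, and a fourth at which it is.
\end{itemize}
The proof of case (a) is self-contained. In particular it gives elementary proofs of the positivity theorems of \cite{Dav} and \cite{Tang}. Case (b) uses one outside result, a theorem in a recent preprint of Fei \cite{Fei}. It contains the mutation-acyclic case announced in \cite{Tang}.

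\subsection{Positivity of generalized quantum cluster algebras}\label{ss:gen}

We allow exchange polynomials
\begin{equation}\label{eq:P}
P_i(y)=\prod_{a}\bigl(1+\rho_{i,a}\,y^{\kappa_{i,a}}\bigr),\qquad \kappa_{i,a}\ge1,
\end{equation}
where the symbols $\rho_{i,a}$ generate an abelian group $\PP$ subject only to $\prod_a\rho_{i,a}=1$. Such a structure has a \emph{split exchange matrix}, with one index for each factor and with symmetrizer $(\kappa_{i,a}d_i)$; see Section~\ref{sec:cluster}. Let $\mathcal A$ and $\mathcal U$ be the quantum cluster algebra and upper cluster algebra, with frozen variables inverted.

\begin{thm}\label{thm:gen}
Suppose that the split exchange matrix satisfies \textup{(a)} or \textup{(b)}.
\begin{enumerate}
\item Every quantum cluster monomial has coefficients in $\N[v^{\pm1}][\PP]$ in every cluster.
\item There is a $\Z[v^{\pm1}]$-linearly independent set $\calL\subseteq\mathcal U$ whose elements have coefficients in $\N[v^{\pm1}][\PP]$ in every cluster. Up to powers of $v$, it is independent of the seed and contains all cluster monomials.
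\item The product of a cluster monomial and an element of $\calL$ is an $\N[v^{\pm1}]$-linear combination of $\calL$. In particular $\mathcal A\subseteq\operatorname{span}\calL\subseteq\mathcal U$, and $\calL$ is a basis whenever $\mathcal A=\mathcal U$.
\end{enumerate}
\end{thm}

Theorem~\ref{thm:main} is the case $P_i=1+y$ of part (1).

\begin{rem}
One would like quantum positivity for every skew-symmetrizable matrix, and in terms of the coefficients of arbitrary polynomials $P_i$. We fall short of this in two ways. First, there is a rank-four matrix with two bad primes to which our method provably does not apply (Example~\ref{ex:obstruction}); we neither prove nor disprove positivity for it. Second, for a general $P_i$, factored into linear terms, we obtain positivity in the $\rho_{i,a}$ and not in the coefficients of $P_i$. Thus Theorem~\ref{thm:gen} strengthens the Laurent positivity of \cite{BLM} in the stated range, but its specialization at $v=1$ does not recover all of that theorem.
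\end{rem}

\subsection{Mutation of modules}

We attach to a seed a class of finite-dimensional graded modules. The central result, Theorem~\ref{thm:mutation}, says that the mutation of the character of a module is again the character of a module. A cluster monomial is the character of a one-dimensional module in its own seed, so positivity follows.

Several ingredients come from earlier work. The defining relations are modeled on the shifted quiver Yangians of Li--Yamazaki and Galakhov--Li--Yamazaki \cite{LY,GLY}. Invariance of quiver Yangians under Seiberg duality was conjectured in \cite{LY}, and for special quivers it is realized by odd reflections; see for instance \cite{Bao}. Our bond factors involve variables of unequal degrees, like the polynomials defining quiver Hecke algebras \cite{KL,Rou}. The vertex operators of Section~\ref{sec:fock} are a form of the boson--fermion correspondence \cite{KR}.

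Bond factors must cancel along oriented $2$-cycles. In characteristic zero, roots of unity can prevent this, exactly as for unfoldings and species \cite{LZ,Fei}. In characteristic $p$, the identity $x^p-y^p=(x-y)^p$ removes the obstruction at $p$. This is the origin of condition (a).

\subsection{Structure of the paper}

Section~\ref{sec:lifts} introduces root data and their lifts, and Section~\ref{sec:modules} the modules. Section~\ref{sec:fock} collects the facts on Fock space that are used in Section~\ref{sec:mutation} to mutate modules. Section~\ref{sec:good} constructs lifts under (a) and (b). Theorem~\ref{thm:gen} is proved in Section~\ref{sec:cluster}.

\section{Root data and their lifts}\label{sec:lifts}

Throughout, $[a]_+=\max(a,0)$, and $\Bbbk$ is an algebraically closed field of any characteristic.

\subsection{Root data}

\begin{defn}
A \emph{root datum} $\bs$ consists of a lattice $M$ with an integral skew form $\Lambda$, finitely many linearly independent vectors $b_i\in M$ ($i\in I$), and positive integers $d_i$ such that $h_i\coloneqq\Lambda(b_i,-)/d_i$ is integer-valued. Its \emph{exchange matrix} is $b_{ij}=h_i(b_j)$.
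\end{defn}

The mutation $\mu_k\bs$ has the same $M,\Lambda,d_i$, and
\[
b_k'=-b_k,\qquad b_j'=b_j+[b_{kj}]_+b_k\quad(j\ne k).
\]
Then $h_j'=h_j+[-b_{jk}]_+h_k$, and the exchange matrix undergoes the usual matrix mutation.

The quantum torus of $\bs$ has a $\Z[v^{\pm1}]$-basis $X^m$ ($m\in M$) with $X^mX^{m'}=v^{\Lambda(m,m')}X^{m+m'}$. We also use the commutative product $X^m*X^{m'}=X^{m+m'}$. Fix $k$, and for $s\ge0$ put
\[
\Pi_s=\prod_{r=0}^{s-1}\bigl(1+v^{d_k(s-1-2r)}X^{b_k}\bigr).
\]
For $u$ in the quantum torus, let $u_s$ be its part supported on $h_k=s$. We write $u'=\mu_ku$ if $u'$ lies in the quantum torus and
\begin{equation}\label{eq:mu}
u'_s=\Pi_s*u_s\quad(s\ge0),\qquad u_s=\Pi_{-s}*u'_s\quad(s<0).
\end{equation}

\subsection{Lifts}

Write elements of the group ring $\Z[\Bbbk^\times]$ as $F=\sum F(\zeta)[\zeta]$, and put $\overline{[\zeta]}=[\zeta^{-1}]$. Let $N_a$ be the sum of the roots of $x^a-1$, counted with multiplicity. In every characteristic,
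\begin{equation}\label{eq:NN}
N_aN_{a'}=\gcd(a,a')\,N_{\lcm(a,a')}.
\end{equation}

\begin{defn}
A \emph{lift} of $\bs$ is a matrix with entries $F_{ij}\in N_{\lcm(d_i,d_j)}\Z[\Bbbk^\times]$ such that
\[
F_{ii}=0,\qquad F_{ji}=-\overline{F_{ij}},\qquad \textstyle\sum_\zeta F_{ij}(\zeta)=d_ib_{ij}.
\]
It is \emph{coherent} if no entry has coefficients of both signs. Its mutation $F'=\mu_kF$ is given by $F'_{ij}=-F_{ij}$ if $k\in\{i,j\}$, and otherwise by
\begin{equation}\label{eq:Fmut}
F'_{ij}=F_{ij}+\varepsilon_{ij}\,F_{ik}F_{kj}/d_k,
\end{equation}
where $\varepsilon_{ij}$ is $1$ if $b_{ik},b_{kj}>0$, is $-1$ if $b_{ik},b_{kj}<0$, and is $0$ otherwise. A lift is \emph{good} if it and all its iterated mutations are coherent.
\end{defn}

By \eqref{eq:NN}, $\mu_kF$ is a lift of $\mu_k\bs$. Clearly $\mu_k\mu_kF=F$. In characteristic zero these notions correspond to the modulations of \cite{Fei}, from which we take the word ``good''.

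\subsection{Bond factors}

A system of \emph{bond factors} for $F$ is a family of rational functions $\phi_{ij}(z,w)$ with $\phi_{ii}=1$ and $\phi_{ij}(z,w)\phi_{ji}(w,z)=1$, such that
\[
\phi_{ij}(x^{d_i},y^{d_j})=c_{ij}\prod_\zeta(x-\zeta y)^{F_{ij}(\zeta)},\qquad c_{ij}\in\Bbbk^\times.
\]
We call $F_{ij}$ the \emph{divisor} of $\phi_{ij}$. Bond factors exist because $[\zeta]N_L$ is the divisor of $x^L-\zeta^Ly^L$.

Let $F$ be coherent and fix $k$. For $j\ne k$ we can then write
\begin{equation}\label{eq:roots}
\phi_{kj}(z,w)=c_{kj}\prod_{r=1}^{|b_{kj}|}\bigl(z-t_{j,r}(w)\bigr)^{\pm1},
\end{equation}
where the sign is that of $b_{kj}$ and each $t_{j,r}(w)$ is a nonzero multiple of $w^{d_k/d_j}$. The elementary symmetric functions of the $t_{j,r}(w)$ lie in $w\Bbbk[w]$. Put
\[
\alpha_j=[b_{kj}]_+,\qquad \beta_j=[-b_{kj}]_+,\qquad \Nm_j^w(u)=\prod_{r=1}^{\alpha_j}u\bigl(t_{j,r}(w)\bigr).
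\]
The last product is empty if $b_{kj}\le0$. Define $\phi'_{ij}=\phi_{ij}^{-1}$ if $k\in\{i,j\}$, and otherwise
\begin{equation}\label{eq:phimut}
\phi'_{ji}(w,w')=\phi_{ji}(w,w')\,\frac{\Nm_j^w\bigl(\phi_{ki}(-,w')\bigr)}{\Nm_i^{w'}\bigl(\phi_{kj}(-,w)\bigr)}.
\end{equation}

\begin{lem}\label{lem:phi}
The $\phi'_{ij}$ satisfy the conditions on bond factors for $\mu_kF$, except that $\phi'_{jj}=(-1)^{\alpha_j}$ for $j\ne k$.
\end{lem}

\begin{proof}
The identity $\phi'_{ji}(w,w')\phi'_{ij}(w',w)=1$ is clear, and \eqref{eq:roots} gives $\phi'_{jj}=(-1)^{\alpha_j^2}$. Put $w=x^{d_j}$ and $w'=y^{d_i}$. If $b_{kj}>0$, write $t_{j,r}=(\zeta_rx)^{d_k}$, so that $F_{kj}=N_{d_k}\sum_r[\zeta_r]$. As $N_{d_k}F_{ki}=d_kF_{ki}$, the numerator in \eqref{eq:phimut} has divisor
\[
\textstyle\sum_r[\zeta_r^{-1}]F_{ki}=-F_{jk}F_{ki}/d_k.
\]
In the same way, if $b_{ki}>0$ the denominator has divisor $-F_{jk}F_{ki}/d_k$. Together these give \eqref{eq:Fmut}.
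\end{proof}

\section{Modules and their characters}\label{sec:modules}

Fix a root datum $\bs$, a lift $F$ and bond factors $\phi$. We write $\Res$ for the coefficient of $z^{-1}$.

\begin{defn}\label{def:module}
A \emph{module} is a finite-dimensional $\Bbbk$-vector space $V=\bigoplus V_{m,\delta}$, graded by \emph{weight} $m\in M$ and \emph{degree} $\delta\in\Z$. It is equipped with operators $e_i[a]$, $f_i[a]$, linear in $a\in\Bbbk[z]$, and with $\psi_i(z)\in\End(V)[z^{\pm1}]$, subject to the following axioms.
\begin{enumerate}
\item[(M1)] On $V_m$, the operators $e_i[z^r]$ and $f_i[z^r]$ have weights $b_i$ and $-b_i$ respectively, and both have degree $d_i(2r+1+h_i(m))$.
\item[(M2)] On $V_m$ we have $\psi_i(z)=\sum_{r\ge0}\psi_{i,r}z^{h_i(m)-r}$, where $\psi_{i,r}$ has weight $0$ and degree $2d_ir$, and $\psi_{i,0}$ is invertible. All $\psi_{i,r}$ commute with each other.
\item[(M3)] $e_i[a]f_j[a']+f_j[a']e_i[a]=\delta_{ij}\Res(aa'\psi_i)$.
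\item[(M4)] With $\phi_{ij}(z,w)^{\pm1}$ expanded in nonnegative powers of $w$,
\[
\psi_i(z)e_j[a(w)]=e_j[a(w)\phi_{ij}(z,w)]\,\psi_i(z),\qquad
\psi_i(z)f_j[a(w)]=f_j[a(w)/\phi_{ij}(z,w)]\,\psi_i(z).
\]
\end{enumerate}
The \emph{character} of $V$ is $\ch V=\sum\dim V_{m,\delta}\,v^\delta X^m$. The set of all characters is denoted by $\calC(\bs,F)$.
\end{defn}

By (M1), $e_i[z^r]=f_i[z^r]=0$ for large $r$, so $a$ may be a power series. By (M2), $\psi_i(z)^{-1}$ is again a Laurent polynomial. Submodules are understood to be graded.

Choose functions $n_i\colon M\to\Z$ with $n_i(m+b_j)=n_i(m)+\delta_{ij}$, and call $\sum_in_i(m)$ the \emph{level} of $m$.

\begin{lem}\label{lem:twist}
\textup{(1)} The set $\calC(\bs,F)$ does not depend on the choice of bond factors.

\textup{(2)} Suppose that $V$ satisfies the axioms with the following change: there are parities $|i|\in\Z/2$ such that the left side of \textup{(M3)} is $e_if_j-(-1)^{|i||j|}f_je_i$, and $\phi_{ii}=(-1)^{|i|+1}$. Then $\ch V\in\calC(\bs,F)$.
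\end{lem}

\begin{proof}
Given scalars $\sigma_{ij}\in\Bbbk^\times$, let $\sigma_i$ and $\tau_i$ act on $V_m$ by $\prod_j\sigma_{ij}^{n_j(m)}$ and $\prod_j\sigma_{ji}^{-n_j(m)}$. For (1), take $\sigma_{ii}=1$. The operators $e_i\sigma_i$, $f_i\tau_i$, $\psi_i\sigma_i\tau_i$ define a module for the bond factors $\phi_{ij}\sigma_{ij}/\sigma_{ji}$. For (2), take $\sigma_{ij}=(-1)^{|i||j|+1}$. The operators $e_i\sigma_i$, $f_i$, $\sigma_{ii}\psi_i\sigma_i$ define a module for the bond factors $\sigma_{ij}\phi_{ij}$.
\end{proof}

We have imposed no relations among the $e_i$ or among the $f_i$. The ones we need hold automatically in simple modules. To state them, attach the variable $z$ to an index $k$ and the variable $w$ to an index $j\neq k$. For $G=a(z)a'(w)$ put $(e_ke_j)[G]=e_k[a]e_j[a']$ and $(e_je_k)[G]=e_j[a']e_k[a]$, and extend linearly. The same notation is used for other pairs of operators.

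\begin{lem}\label{lem:simple}
Let $V$ be a simple module.
\begin{enumerate}
\item A nonzero homogeneous vector killed by all $f_i[a]$ has minimal level in $V$.
\item We have $e_k[a]^2=f_k[a]^2=0$. If $j\ne k$ and $\phi_{kj}=Q^+/Q^-$ with polynomials $Q^\pm$, then for all $G\in\Bbbk[z,w]$,
\[
(e_ke_j)[GQ^-]=-(e_je_k)[GQ^+],\qquad (f_kf_j)[GQ^+]=-(f_jf_k)[GQ^-].
\]
\end{enumerate}
\end{lem}

\begin{proof}
By (M3) and (M4), each $f_i$ can be moved to the right end of any word. So a vector $x$ as in (1) generates a submodule spanned by words in the $e_i$ and $\psi_{i,r}$ applied to $x$. This submodule is $V$, which proves (1).

Let $T=(e_ke_j)[GQ^-]+(e_je_k)[GQ^+]$. It commutes with $f_i$ for $i\ne j,k$. Moreover
\begin{align*}
f_k[c]T-Tf_k[c]&=\Res_z\,c(z)\bigl(\psi_k(z)e_j[GQ^-]-e_j[GQ^+]\psi_k(z)\bigr),\\
f_j[c]T-Tf_j[c]&=\Res_w\,c(w)\bigl(\psi_j(w)e_k[GQ^+]-e_k[GQ^-]\psi_j(w)\bigr).
\end{align*}
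Both vanish by (M4), since $\phi_{kj}Q^-=Q^+$ and $\phi_{jk}Q^+=Q^-$. Likewise $T=e_k[a]^2$ commutes with all $f_i$, because $\phi_{kk}=1$. In either case, suppose that $T\ne0$, and take a weight vector $x$ of least level with $Tx\ne0$. Then all $f_i$ kill $Tx$, and $Tx$ has higher level than $x$. This contradicts (1). The relations among the $f_i$ follow by exchanging $e$ with $f$, inverting $\phi$, and reversing levels.
\end{proof}

\begin{lem}\label{lem:cone}
\textup{(1)} If $h_i(g)\ge0$ for all $i$, then $\calC(\bs,F)$ contains $X^g$ and is stable under left and right multiplication by $X^g$.

\textup{(2)} The character of a simple module is $v^rL_g$ for some $r\in\Z$ and $g\in M$. Here $L_g$ depends only on $g$, and is the sum of $X^g$ and terms of higher level. In particular the $L_g$ are linearly independent.
\end{lem}

\begin{proof}
(1) A line of weight $g$ with $e_i=f_i=0$ and $\psi_i=z^{h_i(g)}$ is a module. Given any module $V$, move $V_{m,\delta}$ to weight $m+g$ and degree $\delta+\Lambda(g,m)$. Replace $e_i[a]$ by $e_i[z^{h_i(g)}a]$ and $\psi_i$ by $z^{h_i(g)}\psi_i$. Since $\Lambda(g,b_i)=-d_ih_i(g)$, this is a module, and its character is $X^g\ch V$. For right multiplication, use $\Lambda(m,g)$ and modify $f_i$ in place of $e_i$.

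(2) Let $g$ be a weight of minimal level, and let $x\in V_g$ be a common eigenvector of the $\psi_{i,0}$ of maximal degree. After rescaling $f_i$ and $\psi_i$, we have $\psi_i(z)x=z^{h_i(g)}x$. Then $V$ is spanned by words in the $e_i$ applied to $x$. By Lemma~\ref{lem:simple}(1), every nonzero homogeneous vector is sent to a nonzero multiple of $x$ by some word in the $f_i$. So the graded dimensions of $V$ are ranks of the pairing between $e$-words and $f$-words. This pairing is computed from (M3), (M4) and $g$ alone.
\end{proof}

\section{Vertex operators on Fock space}\label{sec:fock}

The results of this section are standard in characteristic zero \cite{KR}. We include proofs because we need them over any field.

Consider the Clifford algebra with generators $\gamma(a)$, $\gamma^*(a)$, linear in $a\in\Bbbk[z^{\pm1}]$, and relations
\[
\gamma(a)^2=\gamma^*(a)^2=0,\qquad \gamma(a)\gamma^*(a')+\gamma^*(a')\gamma(a)=\Res(aa').
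\]
The \emph{Fock space} $\calF$ is the module generated by a vector $|0\rangle$ subject to $\gamma(a)|0\rangle=\gamma^*(a)|0\rangle=0$ for $a\in\Bbbk[z]$. It is the exterior algebra on the $\gamma(z^{-r})$ and $\gamma^*(z^{-r})$, $r\ge1$. The operators $\gamma(z^r)$ and $\gamma^*(z^r)$ have \emph{charge} $1$ and $-1$ respectively, and both have \emph{energy} $2r+1$. They kill any given vector when $r$ is large, so $a$ may be a Laurent series.

Let $R$ be a commutative $\Bbbk$-algebra and $u\in R[[z]]$ a unit. The substitution $\gamma(a)\mapsto\gamma(a/u)$, $\gamma^*(a)\mapsto\gamma^*(au)$ preserves all defining relations of $\calF$. So there is a unique operator $\Gamma_u$ on $R\otimes\calF$ which fixes $|0\rangle$ and satisfies
\begin{equation}\label{eq:Gamma}
\Gamma_u\gamma(a)=\gamma(a/u)\Gamma_u,\qquad \Gamma_u\gamma^*(a)=\gamma^*(au)\Gamma_u.
\end{equation}
We have $\Gamma_u\Gamma_{u'}=\Gamma_{uu'}$. For $c\in R^\times$, the operator $\Gamma_c$ acts on charge $n$ by $c^{-n}$.

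Put $\gamma\langle t\rangle=\sum_{r\in\Z}\gamma(z^r)t^{-r-1}$, a map $\calF\to\calF((t))$, and define $\gamma^*\langle t\rangle$ likewise. Then
\begin{equation}\label{eq:field}
\gamma^*(a)\gamma\langle t\rangle+\gamma\langle t\rangle\gamma^*(a)=a(t),\qquad
\Gamma_u\gamma\langle t\rangle=u(t)^{-1}\gamma\langle t\rangle\Gamma_u.
\end{equation}
Every formula has a mirror image, obtained by exchanging $\gamma$ with $\gamma^*$ and $\Gamma_u$ with $\Gamma_{1/u}$.

\begin{lem}\label{lem:Omega}
Let $t_1,\dots,t_p$ be indeterminates, $Q=\prod_r(z-t_r)$ and $\Delta=\prod_{r<r'}(t_{r'}-t_r)$. Then
\[
\Omega_Q=\Delta^{-1}\gamma\langle t_1\rangle\cdots\gamma\langle t_p\rangle\Gamma_Q,\qquad
\Omega_{1/Q}=\Delta^{-1}\gamma^*\langle t_1\rangle\cdots\gamma^*\langle t_p\rangle\Gamma_{1/Q}
\]
are symmetric power series in the $t_r$ with coefficients in $\End\calF$. For $\phi=Q^{\pm1}$ and $\pi=\pm p$, the following hold.
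\begin{enumerate}
\item $\Omega_\phi\gamma(a)=(-1)^p\gamma(a/\phi)\Omega_\phi$ and $\Omega_\phi\gamma^*(a)=(-1)^p\gamma^*(a\phi)\Omega_\phi$, where $1/Q$ is expanded in nonnegative powers of the $t_r$.
\item $\Gamma_u\Omega_\phi=\prod_ru(t_r)^{\mp1}\,\Omega_\phi\Gamma_u$ for $u$ independent of the $t_r$.
\item $\Omega_\phi$ has charge $\pi$. If each $t_r$ is given energy $2$, then on vectors of charge $n$ it is homogeneous of energy $-2\pi n-\pi^2$.
\end{enumerate}
\end{lem}

\begin{proof}
By the mirror symmetry it suffices to treat $\phi=Q$. Let $T=\gamma\langle t_1\rangle\cdots\gamma\langle t_p\rangle\Gamma_Q$. Since $Q(t_r)=0$, formulas \eqref{eq:Gamma} and \eqref{eq:field} give, for Laurent polynomials $a$,
\begin{equation}\label{eq:T}
T\gamma^*(a)=(-1)^p\gamma^*(aQ)T,\qquad T\gamma(aQ)=(-1)^p\gamma(a)T.
\end{equation}
The space $\calF$ is spanned by words in the $\gamma^*(a)$ applied to the vectors $|n\rangle=\gamma(z^{-n})\cdots\gamma(z^{-1})|0\rangle$, $n\ge0$. We have $\Gamma_Q|n\rangle=Q(0)^{-n}|n\rangle$, and $\gamma(z^r)|n\rangle=0$ for $r\ge-n$. Hence
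\[
T|n\rangle=\pm\prod_{r=1}^p\Bigl(\sum_{\nu\ge0}\gamma(z^{-n-1-\nu})t_r^\nu\Bigr)|n\rangle.
\]
This power series is antisymmetric and vanishes when two of the $t_r$ agree. So it is $\Delta$ times a symmetric power series. By the first formula in \eqref{eq:T}, the same holds for $T\xi$ for all $\xi\in\calF$.

Now (1) follows from \eqref{eq:T} by $t$-adic continuity, and (2) follows from \eqref{eq:field}. For (3), each $\gamma\langle t_r\rangle$ has energy $-1$, the operator $\Gamma_Q$ has energy $-2pn$, and $\Delta$ has energy $p(p-1)$.
\end{proof}

\section{Mutation of modules}\label{sec:mutation}

This section proves the following theorem.

\begin{thm}\label{thm:mutation}
Let $F$ be a coherent lift of $\bs$ and let $k\in I$. For every $u\in\calC(\bs,F)$, the mutation $\mu_ku$ exists and lies in $\calC(\mu_k\bs,\mu_kF)$.
\end{thm}

Passing to composition factors, we may assume that $u=\ch V$ with $V$ simple. Write $d=d_k$ and $\psi=\psi_k$.

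\subsection{The mutated space}

Regard $V$ as a super vector space by level, and $\calF$ by charge. Let $W=V\otimes\calF$ with the Koszul sign rule, so that operators on different factors supercommute. From now on $[\,,\,]$ is the supercommutator. If $x\in V_{m_0,\delta}$, and $\xi\in\calF$ has charge $n$ and energy $\epsilon$, we give $x\otimes\xi$
\begin{equation}\label{eq:grading}
\text{weight }\ m_0+nb_k\quad\text{and degree }\ \delta+d\bigl(\epsilon+nh_k(m_0)\bigr).
\end{equation}
A subscript $s$ denotes the part of a graded space on which $h_k=s$. On $W_s$, the operators $\gamma(z^r)$ and $\gamma^*(z^r)$ have degrees $d(2r+1+s)$ and $d(2r+1-s)$.

We extend $\gamma$ and $\gamma^*$ linearly over the coefficients of $\psi^{\pm1}$. These coefficients commute with $e_k$ and $f_k$, since $\phi_{kk}=1$. For $a\in\Bbbk[[z]]$ put
\[
D(a)=e_k[a]+\gamma(a),\qquad D^*(a)=f_k[a]-\gamma^*(a\psi).
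\]
By Lemma~\ref{lem:simple}(2) and (M3), these operators square to zero and anticommute with each other. The operators $D(z^r)$ and $D^*(z^r)$ have weights $b_k$ and $-b_k$, and on $W_s$ both have degree $d(2r+1+s)$. Define
\[
V'=\{x\in W\mid D(a)x=D^*(a)x=0\text{ for all }a\}.
\]

\begin{lem}\label{lem:char}
The space $V'$ is finite-dimensional, and $\ch V'=\mu_k\ch V$.
\end{lem}

\begin{proof}
List the operators $D(z^r)$, $D^*(z^r)$, $r\ge0$, as $D_1,D_2,\dots$. Match them with $\gamma^*(z^{-r-1})$ and $-\gamma(z^{-r-1}/\psi)$ respectively, listed as $C_1,C_2,\dots$. Then $[D_\nu,C_{\nu'}]=\delta_{\nu\nu'}$. For a finite set $J$, let $C_J$ and $D_J$ be the ordered products. If $y\in V'$ and $|J'|\ge|J|$, then $D_{J'}C_Jy=\pm\delta_{JJ'}y$. So each $C_J$ is injective on $V'$, and the sum $\sum_JC_JV'$ is direct.

This sum is all of $W$. Indeed, for $0\neq x\in W$ only finitely many $D_Jx$ are nonzero; let $l$ be the largest $|J|$ that occurs. For $|J|=l$ we have $D_Jx\in V'$. With suitable signs, $x-\sum_{|J|=l}\pm C_JD_Jx$ is zero or has smaller $l$, and we conclude by induction.

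On $W_s$, both operators $C_\nu$ belonging to $r$ have degree $-d(s+2r+1)$. Put $Y=X^{b_k}$ and compute $\ch W_s$ in two ways, in the commutative domain $\Z[M]((v^{-1}))$. After cancelling $\prod_{r\ge0}(1+v^{-d(s+2r+1)}Y^{-1})$, we get
\[
\ch V_s*\prod_{r\ge0}\bigl(1+v^{d(s-2r-1)}Y\bigr)=\ch V'_s*\prod_{r\ge0}\bigl(1+v^{d(-s-2r-1)}Y\bigr).
\]
Cancelling the remaining common factors gives \eqref{eq:mu}. For $s<0$ this implies $\ch V'_s\le\ch V_s$ coefficientwise, so $V'$ is finite-dimensional.
\end{proof}

\subsection{The mutated operators}

Let $j\ne k$. Write $\phi_{kj}=Q_j^+/Q_j^-$, where $Q_j^\pm$ are polynomials and one of them is $1$. Coherence makes this possible, and their degrees in $z$ are $\alpha_j$ and $\beta_j$.

By \eqref{eq:roots} we have $\phi_{kj}=cQ^{\pm1}$, where $Q$ is as in Lemma~\ref{lem:Omega} with $t_r=t_{j,r}(w)$. As $\Omega_{Q^{\pm1}}$ is symmetric, this specialization gives a power series
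\[
\Omega_j(w)\coloneqq\Omega_{Q^{\pm1}}\Gamma_c=\sum_{\nu\ge0}\Omega_{j,\nu}w^\nu.
\]
Let $u_j\in\Bbbk[w^{\pm1}][[z]]$ be the expansion of $\phi_{kj}(z,w)$ in powers of $z$. Its constant term is a nonzero multiple of $w^{-b_{jk}}$, so it is a unit. Put
\[
\tilde e_j[a]=\sum_\nu e_j[aw^\nu]\,\Omega_{j,\nu},\qquad \Theta_j(w)=\psi_j(w)\Gamma_{u_j}.
\]

\begin{lem}\label{lem:comm}
The following hold on $W$.
\begin{enumerate}
\item $\tilde e_j$ supercommutes with $D^*(a)$ and $\gamma(a/\psi)$, and $f_j$ supercommutes with $D(a)$ and $\gamma^*(a)$.
\item $(D\tilde e_j)[GQ_j^-]=\pm(\tilde e_jD)[GQ_j^+]$ and $(D^*f_j)[GQ_j^+]=-(f_jD^*)[GQ_j^-]$.
\item $\Theta_jD(a)=D(a/u_j)\Theta_j$ and $\Theta_jD^*(a)=D^*(au_j)\Theta_j$.
\end{enumerate}
\end{lem}

\begin{proof}
Moving $\psi$ to the right across $e_j$ multiplies it by $\phi_{kj}$, and moving it across $f_j$ divides it by $\phi_{kj}$. By Lemma~\ref{lem:Omega}(1), moving $\gamma$ to the right across $\Omega_j$ multiplies its argument by $\phi_{kj}$, and moving $\gamma^*$ divides its argument by $\phi_{kj}$, with the Koszul sign. These effects cancel when $\gamma^*(a\psi)$ or $\gamma(a/\psi)$ crosses $\tilde e_j$. Together with (M3), this proves (1). The same rules prove (2) for the summands $\gamma(a)$ and $\gamma^*(a\psi)$, and Lemma~\ref{lem:simple}(2) proves it for the summands $e_k$ and $f_k$. In the first identity the sign is $(-1)^{1+b_{kj}}$ for both summands. Finally, (3) follows from (M4) and \eqref{eq:Gamma}, since $\phi_{jk}(w,z)=1/u_j$.
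\end{proof}

Let $x\in V'$ and consider $D^*(a_1)\cdots D^*(a_l)f_j[a]x$, where $a_r\in\Bbbk[[z,w]]$ and powers of $w$ are moved into the argument of $f_j$. This expression is alternating in the $a_r$. By Lemma~\ref{lem:comm}(2), it depends on each $a_r$ only modulo $Q_j^+$. The $\Bbbk[[w]]$-module $\Bbbk[[z,w]]/(Q_j^+)$ is free with basis $1,z,\dots,z^{\alpha_j-1}$. We conclude:
\begin{itemize}
\item[$(\dagger)$] The expression vanishes if $l>\alpha_j$. If $l=\alpha_j$, then multiplying every $a_r$ by a power series $u(z)$ has the same effect as multiplying $a$ by the determinant $\prod_{r=1}^{l}u(t_{j,r}(w))$. The same holds for $D(a_1)\cdots D(a_l)\tilde e_j[a]x$, with $\beta_j$ in place of $\alpha_j$.
\end{itemize}

Put $\bD_j=D(1)D(z)\cdots D(z^{\beta_j-1})$ and $\bD_j^*=D^*(1)D^*(z)\cdots D^*(z^{\alpha_j-1})$. At least one of these products is empty. Define
\begin{equation}\label{eq:new}
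\begin{aligned}
e_k'[a]&=\gamma^*(a), & f_k'[a]&=\gamma(a/\psi), & \psi_k'(z)&=\psi(z)^{-1},\\
e_j'[a]&=\bD_j\,\tilde e_j[a],\quad & f_j'[a]&=\pm\bD_j^*f_j[a],\quad & \psi_j'(w)&=\Nm_j^w(\psi)\,\Theta_j(w).
\end{aligned}
\end{equation}
The sign depends only on $j$ and is fixed below.

All these operators preserve $V'$. Those in the first row supercommute with $D$ and $D^*$, because the residue of a power series is zero. For $e_j'$ and $f_j'$, use Lemma~\ref{lem:comm}(1) and the vanishing in $(\dagger)$. For $\Theta_j$, and hence for $\psi_j'$, use Lemma~\ref{lem:comm}(3).

The operators $e_k',f_k'$ are odd, and $e_j',f_j'$ have parity $|j|=1+\alpha_j$. By Lemmas~\ref{lem:phi}, \ref{lem:twist}(2) and~\ref{lem:char}, Theorem~\ref{thm:mutation} is a consequence of the next proposition.

\subsection{Verification of the axioms}

\begin{prop}
On $V'$, the operators \eqref{eq:new} satisfy \textup{(M1)--(M4)} for $\mu_k\bs$ and $\phi'$, with the supercommutator in \textup{(M3)}.
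\end{prop}

\begin{proof}
Throughout, $i,j\ne k$.

\emph{Step 1: (M1).} For $e_k'$ and $f_k'$ this follows from $h_k'=-h_k$ and the degrees of $\gamma$ and $\gamma^*$. Now put $\pi=b_{kj}=\alpha_j-\beta_j$. The weight of $e_j'$ is $b_j+(\pi+\beta_j)b_k=b_j'$, and that of $f_j'$ is $-b_j'$.

Consider a tensor as in \eqref{eq:grading}, of weight $m=m_0+nb_k$, and put $s=h_k(m)$ and $\delta_0=d_j(2r+1+h_j(m))$. On the factor $V$, both $e_j[w^r]$ and $f_j[w^r]$ have degree $\delta_0+d\pi n$. Since $f_j$ lowers $s$ by $\pi$, its degree on $W$ is $\delta_0$. Then $\bD_j^*$ adds $d\alpha_j(\alpha_j+s-\pi)=d\alpha_js$. By Lemma~\ref{lem:Omega}(3), the degree of $\tilde e_j[w^r]$ is
\[
\delta_0+d\pi n-d(2\pi n+\pi^2)+d\bigl((s+\pi)(n+\pi)-sn\bigr)=\delta_0+d\pi s.
\]
Then $\bD_j$ adds $d\beta_j(\beta_j+s+\pi)=d\beta_js$. In both cases the total is $\delta_0+d\alpha_js=d_j(2r+1+h_j'(m))$.

\emph{Step 2: (M2).} This is clear for $\psi_k'$. On the same tensor, the three factors $\Nm_j^w(\psi)$, $\psi_j(w)$ and $\Gamma_{u_j}$ are Laurent polynomials in $w$. Their top exponents are $[-b_{jk}]_+s$, $h_j(m_0)$ and $nb_{jk}$, which add up to $h_j'(m)$. In each factor, the coefficient $r$ steps below the top has degree $2d_jr$, and the top coefficient is invertible on $W$. So the top coefficient of $\psi_j'$ is injective on $V'$, hence invertible. All the factors, for all $j$, commute with each other and with $\psi$.

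\emph{Step 3: (M3).} Clearly $[e_k'[a],f_k'[a']]=\Res(aa'/\psi)$. Lemma~\ref{lem:comm}(1) gives $[e_k',f_j']=[e_j',f_k']=0$. It also gives
\begin{equation}\label{eq:ef}
[e_i'[a],f_j'[a']]=\pm\bD_i\bD_j^*\,[\tilde e_i[a],f_j[a']]
=\pm\delta_{ij}\,\bD_j\bD_j^*\Res_w\bigl(aa'\psi_j(w)\Omega_j(w)\bigr).
\end{equation}
We claim that for $y\in V'$,
\begin{equation}\label{eq:key}
\bD_j\bD_j^*\,\Omega_j(w)\Gamma_{u_j}^{-1}y=\pm\Nm_j^w(\psi)\,y.
\end{equation}
Suppose that $p=b_{kj}\ge0$, and first treat $t_1,\dots,t_p$ as indeterminates. We have $D^*(z^\nu)y=0$, and $[D^*(z^\nu),\gamma\langle t\rangle]=-t^\nu\psi(t)$ by \eqref{eq:field}. Hence
\[
\bD_j^*\gamma\langle t_1\rangle\cdots\gamma\langle t_p\rangle y=\pm\det\bigl(t_r^\nu\psi(t_r)\bigr)y=\pm\Delta\prod_r\psi(t_r)\,y.
\]
Cancel $\Delta$ and then specialize $t_r=t_{j,r}(w)$. This gives \eqref{eq:key}. If $b_{kj}<0$, the same argument applies with $[D(z^\nu),\gamma^*\langle t\rangle]=t^\nu$, and both sides equal $\pm y$.

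For $x\in V'$, apply \eqref{eq:key} to $y=\Theta_j(w)x\in V'[w^{\pm1}]$. We obtain $\bD_j\bD_j^*\psi_j(w)\Omega_j(w)x=\pm\psi_j'(w)x$. All signs here and in \eqref{eq:ef} depend only on the indices. So a suitable choice of sign in \eqref{eq:new} turns \eqref{eq:ef} into (M3).

\emph{Step 4: (M4).} The relations for $\psi_k'$ follow from those for $\psi$, which commutes with $D$, $D^*$ and all operators on $\calF$. By \eqref{eq:Gamma},
\[
\psi_j'e_k'[a]=e_k'[au_j]\psi_j',\qquad \psi_j'f_k'[a]=f_k'[a/u_j]\psi_j',
\]
and $u_j$ is the expansion of $\phi'_{jk}(w,z)$.

It remains to move $\psi_j'(w)$ across $e_i'$ and $f_i'$, whose variable we call $w'$. Let $x\in V'$, so that $\Theta_jx\in V'[w^{\pm1}]$. By Lemma~\ref{lem:comm}(3) and $(\dagger)$,
\[
\Theta_jf_i'[a]x=f_i'\bigl[a\,\Nm_i^{w'}(u_j)/\phi_{ji}\bigr]\Theta_jx.
\]
Now move $\Theta_j$ across $e_i'[a]$, and put $U=\prod_{r=1}^{|b_{ki}|}u_j(t_{i,r}(w'))$. Crossing $e_i$ multiplies $a$ by $\phi_{ji}$. If $b_{ki}\ge0$, then $\bD_i=1$, and crossing $\Omega_i$ contributes $U^{-1}$ by Lemma~\ref{lem:Omega}(2). If $b_{ki}<0$, then crossing $\Omega_i$ contributes $U$, and crossing $\bD_i$ contributes $U^{-1}$ by $(\dagger)$. In both cases
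\[
\Theta_je_i'[a]x=e_i'\bigl[a\,\phi_{ji}/\Nm_i^{w'}(u_j)\bigr]\Theta_jx.
\]
Finally, moving $\Nm_j^w(\psi)$ across $e_i'[a]$ multiplies $a$ by $\Nm_j^w(\phi_{ki}(-,w'))$, and moving it across $f_i'[a]$ divides $a$ by the same factor. The total factors are $(\phi'_{ji})^{\pm1}$, with $\phi'_{ji}$ as in \eqref{eq:phimut}.
\end{proof}

\section{Existence of good lifts}\label{sec:good}

\subsection{At most one bad prime}

If all $d_i$ are powers of $p$, then $F_{ij}=d_ib_{ij}[1]$ is a lift in characteristic $p$. It is good because its mutations have the same form. The general construction spreads each $F_{ij}$ as evenly as possible over the roots of unity of order prime to $p$.

\begin{prop}\label{prop:a}
Let $p$ be a prime such that no other prime is bad. Then there is a good lift over $\Bbbk=\overline{\mathbb F}_p$.
\end{prop}

\begin{proof}
Let $\bd'$ be the prime-to-$p$ part of $\bd$, and let $H\subset\Bbbk^\times$ be the group of $\bd'$-th roots of unity. For $i\ne j$ let $q_{ij}$ be the $p$-part of $\lcm(d_i,d_j)$, and put
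\[
L_{ij}=q_{ij}\gcd(\bd',d_ib_{ij}),\qquad K_{ij}=q_{ij}\bd'.
\]
These numbers are computed from the initial matrix and are kept fixed. The number $L_{ij}$ is a multiple of $\lcm(d_i,d_j)$, and it divides both $d_ib_{ij}$ and $K_{ij}$. The element $N_{K_{ij}}$ is a sum of $K_{ij}/L_{ij}$ translates of $N_{L_{ij}}$ by elements of $H$.

For $i<j$, write $d_ib_{ij}=aK_{ij}+rL_{ij}$ with $0\le r<K_{ij}/L_{ij}$. Let $G_{ij}$ be the sum of $r$ of these translates. Then $F_{ij}=G_{ij}+aN_{K_{ij}}$ and $F_{ji}=-\overline{F_{ij}}$ define a lift. It satisfies
\begin{equation}\label{eq:balanced}
F_{ij}\in G_{ij}+\Z N_{K_{ij}}\qquad(i<j).
\end{equation}
Every lift satisfying \eqref{eq:balanced} is coherent, since $0\le G_{ij}\le N_{K_{ij}}$ coefficientwise. So it suffices to show that mutation preserves \eqref{eq:balanced}.

Condition \eqref{eq:balanced} implies $F_{ij}\in N_{L_{ij}}\Z[H]$ for all $i\ne j$. Let $i,k,j$ be distinct and put $L=\lcm(L_{ik},L_{kj})$. No prime dividing $\bd'$ is bad, so the prime-to-$p$ part of $L$ is $\bd'$. Its $p$-part is a multiple of $q_{ij}$. Hence $N_L$ is an integer multiple of $N_{K_{ij}}$ and is invariant under $H$. Since $d_k$ divides $\gcd(L_{ik},L_{kj})$, formula \eqref{eq:NN} gives $F_{ik}F_{kj}/d_k\in\Z N_{K_{ij}}$, as required.
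\end{proof}

\subsection{Triangular extensions}

Put $K=\mathbb C((t))$ and $K_i=\mathbb C((t^{d_i/\bd}))$. Following \cite{Fei}, a \emph{modulation} of $B$ is a family of finite-dimensional $K_i$-$K_j$-bimodules $A_{ij}$ with
\[
b_{ij}=(\dim_KA_{ij}-\dim_KA_{ji})/[K_j:K].
\]
For each pair $i,j$ one records the multiplicities of the simple bimodules, with a minus sign for those in the reverse direction. Under mutation at $k$, composite arrows are formed by tensor product over $K_k$. The modulation is \emph{good} if, after every sequence of mutations, no pair has multiplicities of both signs.

\begin{thm}[{Fei \cite[Theorem E]{Fei}}]
Every matrix in $\mathfrak P$ has a good modulation, for every compatible symmetrizer.
\end{thm}

\begin{prop}\label{prop:b}
If $B\in\mathfrak P$, then there is a good lift over $\mathbb C$.
\end{prop}

\begin{proof}
Let $H_a$ be the group of $a$-th roots of unity. After extending scalars to $\mathbb C((t^{1/\bd}))$, the field $K_i$ splits into factors indexed by $H_\bd/H_{d_i}$. A good modulation becomes a quiver with vertices $(i,\zeta H_{d_i})$ and an action of $H_\bd$, and its simple summands become orbits of arrows. For $\zeta\in H_\bd$, let $F_{ij}(\zeta)$ be the signed number of arrows from $(i,\zeta H_{d_i})$ to $(j,H_{d_j})$. These numbers are the signed multiplicities above. They are invariant under $H_{d_i}H_{d_j}$ and add up to $d_ib_{ij}$, so $F$ is a lift. Composing arrows through the vertices over $k$ is convolution over $H_\bd/H_{d_k}$, which gives $F_{ik}F_{kj}/d_k$. So the multiplicities mutate by \eqref{eq:Fmut}, and $F$ is good.
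\end{proof}

\begin{exmp}\label{ex:obstruction}
Good lifts need not exist. This example is of the kind found in \cite{LZ,Fei}. Let $(d_i)=(1,2,1,3)$ and
\[
d_1b_{12}=d_2b_{23}=2,\qquad d_3b_{34}=d_4b_{41}=3,\qquad b_{13}=b_{24}=0.
\]
Both $2$ and $3$ are bad. Mutating any coherent lift at $2$ and then at $4$ gives $F_{13}=[\zeta]N_2-[\zeta']N_3$ for some $\zeta,\zeta'$. This is never coherent, because $x^2-c$ does not divide $x^3-c'$ for $c\ne0$ over any field.
\end{exmp}

\section{Positivity of generalized quantum cluster algebras}\label{sec:cluster}

\subsection{Generalized quantum seeds}

We follow \cite{BZ,BCDX}, without assuming that the exchange polynomials are reciprocal. Let $n\le\tilde n$. A \emph{seed} consists of
\begin{itemize}
\item a quantum torus over $\Z[v^{\pm1}][\PP]$ with basis $X^m$ ($m\in\Z^{\tilde n}$) and skew form $\Lambda$;
\item vectors $\bw_1,\dots,\bw_n\in\Z^{\tilde n}$ with $\Lambda(\bw_i,m)=d_im_i$ for positive integers $d_i$;
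\item polynomials $P_1,\dots,P_n$ as in \eqref{eq:P}, of degrees $\ell_1,\dots,\ell_n$.
\end{itemize}
The extended exchange matrix has columns $\ell_i\bw_i$. We write $w_{ij}$ for the $i$-th coordinate of $\bw_j$. The cluster variables are $X_i=X^{\mathbf e_i}$, and the cluster monomials of the seed are the $X^m$ with $m_1,\dots,m_n\ge0$.

Mutation at $k\le n$ replaces $X_k$ by
\[
X_k'=X^c*P_k(X^{\bw_k}),\qquad c=-\mathbf e_k+[-\ell_k\bw_k]_+.
\]
Let $E$ be the linear involution that sends $\mathbf e_k$ to $c$ and fixes the other $\mathbf e_i$. The new form is $\Lambda(E-,E-)$, and the new vectors are $\bw_k'=-\bw_k$ and $\bw_j'=E(\bw_j+[w_{kj}]_+\ell_k\bw_k)$. The polynomial $P_k$ is replaced by $y^{\ell_k}P_k(1/y)$, which inverts each $\rho_{k,a}$. Mutation is an involution, and the tori of all seeds lie in one skew field. The algebra $\mathcal A$ is generated over $\Z[v^{\pm1}][\PP]$ by all cluster monomials, and $\mathcal U$ is the intersection of the tori. For $P_i=1+y$ this is the definition of \cite{BZ}.

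\begin{defn}
The \emph{split root datum} of a seed has lattice $M=\Z^{\tilde n}\oplus\PP$, the form pulled back from $\Lambda$, and
\[
b_{(i,a)}=(\kappa_{i,a}\bw_i,\ \rho_{i,a}),\qquad d_{(i,a)}=\kappa_{i,a}d_i.
\]
Its exchange matrix, with entries $b_{(i,a),(j,a')}=\kappa_{j,a'}w_{ij}$, is the \emph{split exchange matrix}.
\end{defn}

Here $h_{(i,a)}(m,\rho)=m_i$. The $b_{(i,a)}$ are linearly independent: in a linear relation the coefficients cannot depend on $a$, by the definition of $\PP$, and the $\bw_i$ are independent. We identify the torus of the root datum with that of the seed by $X^{(m,\rho)}=\rho X^m$.

\begin{lem}\label{lem:dictionary}
Index the basis of the mutated torus by $Z^m\coloneqq X'^{Em}$.
\begin{enumerate}
\item In these coordinates, the split root datum of the mutated seed is obtained by mutating once at every index $(k,a)$, in any order.
\item Suppose that these mutations take $u$ to $\sum c_mX^m$ in the sense of \eqref{eq:mu}. Then $u=\sum c_mZ^m$ in the skew field.
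\end{enumerate}
\end{lem}

\begin{proof}
The exchange matrix vanishes between the indices $(k,a)$, and $\sum_ab_{(k,a)}=(\ell_k\bw_k,1)$. So the mutations negate each $b_{(k,a)}$, and for $j\ne k$ they add $\kappa_{j,a'}[w_{kj}]_+\ell_k\bw_k$ to $b_{(j,a')}$. This proves (1).

For (2), put $Y=X^{\bw_k}$. The $Z^m$ multiply according to $\Lambda$. Moreover $Z^m=X^m$ if $m_k=0$, and $Z^c=X^cP_k(v^{-d_k}Y)$. Since $YX^c=v^{-2d_k}X^cY$, for $m_k=-s\le0$ we get
\[
Z^m=X^mS\quad\text{and hence}\quad X^{-m}=SZ^{-m},\qquad\text{where } S=\prod_{r=0}^{s-1}P_k\bigl(v^{-d_k(2r+1)}Y\bigr).
\]
Now $X^mY^r=v^{rsd_k}X^{m+r\bw_k}$ and $Y^rZ^{-m}=v^{rsd_k}Z^{-m+r\bw_k}$. Therefore $Z^m=X^m*\Pi$ in the old basis and $X^{-m}=Z^{-m}*\Pi$ in the new basis, where $\Pi=\prod_{r=0}^{s-1}P_k(v^{d_k(s-1-2r)}Y)$. By \eqref{eq:P}, $\Pi$ is the product of the polynomials $\Pi_s$ attached to the indices $(k,a)$. Comparing with \eqref{eq:mu} proves (2).
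\end{proof}

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorems~\ref{thm:gen} and~\ref{thm:main}]
By Proposition~\ref{prop:a} or~\ref{prop:b}, the initial split root datum has a good lift. This is the only use of the hypotheses. Mutating the lift along the tree of seeds gives a good lift $F_t$ of the split root datum $\bs_t$ of every seed $t$. View $\calC_t=\calC(\bs_t,F_t)$ as a subset of the skew field.

For adjacent seeds $t$ and $t'$, Theorem~\ref{thm:mutation} and Lemma~\ref{lem:dictionary} give $\calC_t\subseteq\calC_{t'}$. By symmetry these sets are equal. So there is a single set $\calC$ which consists of the characters of modules in every seed. Its elements are therefore Laurent polynomials with coefficients in $\N[v^{\pm1}][\PP]$ in every cluster. By Lemma~\ref{lem:cone}(1), $\calC$ contains every cluster monomial. This proves (1), and with it Theorem~\ref{thm:main}.

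Let $\calL$ be the set of elements $L_g$ of Lemma~\ref{lem:cone}(2) for one seed. It is linearly independent, and its $\N[v^{\pm1}]$-span is $\calC$. So the $v^rL_g$ are exactly the nonzero elements of $\calC$ that are not sums of two nonzero elements of $\calC$. This description does not involve the seed. A cluster monomial is such an element, being a single monomial in its own seed. This proves (2). Finally, Lemma~\ref{lem:cone}(1), applied in the appropriate seed, shows that $\calC$ is stable under multiplication by any cluster monomial and by $\PP$. This proves (3).
\end{proof}

\end{document}
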